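\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\H}{\mathrm{H}}
\newcommand{\ad}{\mathbf{A}}
\newcommand{\tr}{\mathrm{tr}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\loc}{loc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
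\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Zero-cycles on products of elliptic curves]{The local--global principle for zero-cycles on products of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A conjecture of Colliot-Th\'el\`ene, Sansuc, Kato and Saito predicts that the Brauer group accounts for all constraints on the local classes of zero-cycles on a smooth projective variety over a number field. Assuming finiteness of Tate--Shafarevich groups, we prove its $\ell$-primary part for products of elliptic curves whose mod $\ell$ Galois representations are large and pairwise independent, and for the associated Kummer surfaces. The ground field is required to have a real place, unless the $j$-invariants are non-integral. This gives the whole conjecture for almost all products of two elliptic curves over $\Q$, and for their Kummer surfaces. The global cycles are built from points which parity forces to exist over suitable quadratic and dihedral extensions.
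\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Let $X$ be a smooth, projective, geometrically irreducible variety over a number field $k$, and write $X_v$ for its base change to a completion $k_v$. A basic problem is to decide which families of zero-cycles on the $X_v$ can be approximated by a zero-cycle on $X$. Let $\CH_{0,\ad}(X)$ be the product of the Chow groups $\CH_0(X_v)$ over all places, where at an archimedean place we divide by the norms from $\bar{k}_v$. Fix a prime $\ell$, and let a hat denote $\ell$-adic completion. Evaluation of Brauer classes and global reciprocity give a complex
\begin{equation}\label{eq:E}
\widehat{\CH_0(X)} \to \widehat{\CH_{0,\ad}(X)} \to \Hom(\Br X(\ell), \Q/\Z).
\end{equation}
\emph{Conjecture (E)} asserts that~\eqref{eq:E} is exact for every $X$ and every $\ell$. It is due to Colliot-Th\'el\`ene and Sansuc~\cite{CTS}, Kato and Saito~\cite{KS} and Colliot-Th\'el\`ene~\cite{CT95}; we follow the formulation in~\cite[Section~1.1]{W}.

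For a curve, the conjecture holds if the Jacobian has finite Tate--Shafarevich group: see Saito~\cite{Saito} and~\cite[Section~1.1]{W}. For an elliptic curve it is equivalent to the finiteness of every $\ell$-primary part of that group, so a hypothesis of this kind is unavoidable for abelian varieties. In higher dimension, Harpaz and Wittenberg~\cite{HW16,HW20} proved the conjecture for many fibrations with rationally connected fibres, and for compactified homogeneous spaces of linear groups.

Much less is known when $X$ carries a non-zero holomorphic $2$-form. Gazaki~\cite{Gazaki} and Gazaki and Love~\cite{GL} obtained evidence, one prime at a time, for certain products of elliptic curves and certain Kummer surfaces. Ieronymou~\cite{Ier} deduced approximation results for zero-cycles on K3 surfaces from Skorobogatov's conjecture on their rational points. We know of no earlier proof of the full conjecture for an abelian surface or a K3 surface, even granting finiteness of Tate--Shafarevich groups. The difficulty lies in the Albanese kernel. To produce a useful element of it on $E_1 \times E_2$, one needs points on both curves which are defined over the same number field and have prescribed local behaviour.

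In this article we construct such points. Call two elliptic curves $E_1, E_2$ over $k$ \emph{$\ell$-independent} if the image of the absolute Galois group of $k$ in $\Aut E_1[\ell] \times \Aut E_2[\ell]$ contains $\SL_2(\F_\ell) \times \SL_2(\F_\ell)$. We consider elliptic curves $E_1, \dotsc, E_d$ satisfying the following conditions.
\begin{enumerate}[(a)]
\item\label{hyp:ind} The $E_i$ are pairwise $\ell$-independent.
\item\label{hyp:sign} Either $k$ has a real place, or no $j(E_i)$ is an algebraic integer.
\item\label{hyp:sha} The group $\Sha(E_i/F)$ is finite for every $i$ and every finite extension $F/k$.
\end{enumerate}
We prove that~\eqref{eq:E} is then exact for $E_1 \times \dotsb \times E_d$ (Corollary~\ref{cor:E}) and for the Kummer surface of $E_1 \times E_2$ (Theorem~\ref{thm:kummer}). The prime $\ell=2$ is included, and nothing is assumed about the reduction at $\ell$. Over $\Q$, condition~(\ref{hyp:sign}) is automatic, and almost all pairs of curves satisfy~(\ref{hyp:ind}) for every $\ell$. The results are conditional on~(\ref{hyp:sha}), and they say nothing at primes where~(\ref{hyp:ind}) fails; in particular, they do not cover $E \times E$.

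Several ingredients come from earlier work. Shrinking the $2$-Selmer groups of two curves by a common quadratic twist, until finiteness of $\Sha$ produces rational points, is the method of Skorobogatov and Swinnerton-Dyer~\cite{SSD} and of Harpaz and Skorobogatov~\cite{HS}. Twists of degree $\ell$, growth of ranks in dihedral extensions, and the control of Selmer groups one prime at a time are taken from Mazur and Rubin~\cite{MR07,MR10} and Klagsbrun, Mazur and Rubin~\cite{KMR}. \c{C}iperiani and Wiles~\cite{CW} used anticyclotomic extensions to split torsors under an elliptic curve. Our new step is to find one cyclic extension in which a given cohomology class of $E_1$ becomes the class of a point, and from which a given point of $E_2$ is a trace.

\subsection{Overview}

Section~\ref{sec:symbols} describes the Albanese kernel of a product of elliptic curves in terms of symbols. In Section~\ref{sec:twists} we recall the twist of an elliptic curve by a character of order $\ell$, and compute the local conditions defining its Selmer group. Section~\ref{sec:split} contains the main construction: given a suitable cohomology class for each of two curves, we find a single twist on which both classes come from rational points. In Section~\ref{sec:products} we turn these points into zero-cycles and deduce Conjecture~(E) for products. Section~\ref{sec:kummer} treats Kummer surfaces.

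\subsection{Notation}

For an Abelian group $M$, we put $M/\ell = M/\ell M$ and $\widehat{M} = \varprojlim M/\ell^n M$, and write $M(\ell)$ for the $\ell$-primary torsion. The absolute Galois group of a field $F$ is $G_F$. For a finite extension $F'/F$, we write $N_{F'/F}$ for the push-forward of zero-cycles and $\Tr_{F'/F}$ for the trace on points of an elliptic curve $E$. The Kummer map is $\delta \colon E(F) \to \H^1(F,E[\ell])$. The localisation of a cohomology class $\xi$ at a place $v$ is $\xi_v$ or $\loc_v \xi$. We refer to~\cite[Chapter~I]{Milne} for local duality, Poitou--Tate duality and the Cassels--Tate pairing.

\section{Symbols}\label{sec:symbols}

Let $X = E_1 \times \dotsb \times E_d$ be a product of elliptic curves over a field $F$ of characteristic zero. The material of this section is standard; see Raskind and Spiess~\cite{RS}.

Let $e_i$ be the endomorphism of $\CH_0(X)$ induced by the map $X \to X$ which replaces the $i$th coordinate by $0$. The $e_i$ are commuting idempotents. Hence $\CH_0(X)$ is the direct sum of the images of the projectors
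\[
\pi_I = \prod_{i \in I} (1-e_i) \prod_{i \notin I} e_i, \qquad I \subset \{1, \dotsc, d\},
\]
and this decomposition is compatible with base change and with the maps $N_{F'/F}$. The image of $\pi_\emptyset$ is $\Z$, and that of $\pi_{\{i\}}$ is $E_i(F)$. The sum of the remaining images is the \emph{Albanese kernel} $T(X)$.

For $x \in X(F)$, the class $\pi_I[x]$ is the external product of the cycles $[x_i]-[0]$ for $i \in I$ and the cycles $[0]$ for $i \notin I$. If $I = \{i_1 < \dotsb < i_r\}$, we denote it by $\{x_{i_1}, \dotsc, x_{i_r}\}$ and call it a \emph{symbol} of length $r$.

\begin{lemma}\label{lem:symbols}
Symbols are additive in each entry. If $F'/F$ is finite and all entries of a symbol $s$ over $F'$ but one are defined over $F$, then $N_{F'/F}\, s$ is obtained by replacing that entry by its trace. The group $T(X)$ is generated by the classes $N_{F'/F}\, s$, where $F'/F$ is finite and $s$ is a symbol over $F'$ of length at least $2$.
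\end{lemma}

\begin{proof}
The map $x \mapsto [x]-[0]$ from the points of an elliptic curve to its Chow group is a homomorphism, and carries traces to push-forwards. Together with the projection formula, this gives the first two statements. For the third, apply $\pi_I$ to the closed points of $X$.
\end{proof}

\begin{lemma}\label{lem:good}
Suppose that $F$ is a non-archimedean local field of residue characteristic different from $\ell$, and that all the $E_i$ have good reduction. Then $T(X)/\ell=0$.
\end{lemma}

\begin{proof}
Consider a symbol $\{a, b, \dotsc\}$ over a finite extension $F'$. Over some finite unramified extension $F''/F'$ we have $a = \ell a'$. The trace map of an elliptic curve with good reduction is surjective in an unramified extension~\cite[Section~4]{Mazur}, so $b = \Tr_{F''/F'} b'$ for some $b'$. The symbol is therefore equal to $\ell N_{F''/F'} \{a', b', \dotsc\}$.
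\end{proof}

\begin{remark}
At other places $T(X)/\ell$ need not vanish. For example, let $E_1, E_2$ be elliptic curves over $\R$, and suppose that $a \in E_1(\R)$ and $b \in E_2(\R)$ lie off the identity components. Then $\{a,b\}$ has one point on each of the four components of $X(\R)$, and so is not divisible by $2$.
\end{remark}

\section{Cyclic twists and Selmer groups}\label{sec:twists}

\subsection{Cyclic twists}

Let $E$ be an elliptic curve over a field $K$ of characteristic zero, and let $\chi \colon G_K \to \Z/\ell$ be a continuous homomorphism, possibly zero. Define an abelian variety $A_\chi$ over $K$ as follows. Its geometric points are the tuples $P = (P_j)_{j \in \Z/\ell}$ of points of $E$ with $\sum_j P_j=0$, and the Galois action is
\[
(gP)_j = g(P_{j-\chi(g)}).
\]
The shift $(\sigma P)_j = P_{j+1}$ gives an action of $\Z[\zeta_\ell]$ on $A_\chi$. The isogeny $\phi = \sigma-1$ has kernel $E[\ell]$, embedded diagonally, and so defines an injection
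\[
\delta_\chi \colon A_\chi(K)/\phi A_\chi(K) \to \H^1(K,E[\ell]).
\]
If $\chi$ is non-zero and cuts out $L/K$, then $P \mapsto P_0$ identifies $A_\chi(K)$ with the kernel of $\Tr_{L/K}$ on $E(L)$. If $\ell=2$, then $A_\chi$ is the quadratic twist of $E$ and $\delta_\chi$ is its Kummer map.

\begin{lemma}\label{lem:twist}
\begin{enumerate}[(i)]
\item\label{tw:split} If $\chi=0$, then the image of $\delta_\chi$ is $\delta(E(K))$.
\item\label{tw:res} If $\chi$ is non-zero and cuts out $L$, then every class in the image of $\delta_\chi$ restricts to an element of $\delta(E(L))$.
\item\label{tw:trace} With the same notation, if $Q \in E(K)$ and $\delta(Q)$ lies in the image of $\delta_\chi$, then $Q$ lies in $\Tr_{L/K} E(L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The solutions $R \in A_\chi(\bar{K})$ of $\phi R = P$ are given by
\begin{equation}\label{eq:R}
R_j = R_0 + P_0 + \dotsb + P_{j-1}, \qquad \ell R_0 = \sum_{j=0}^{\ell-1} j P_j.
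\end{equation}
So, when $\chi=0$, we have $\delta_\chi(P) = \delta(\sum_j jP_j)$. Taking $P = (-a,a,0,\dotsc,0)$ shows that every $\delta(a)$ occurs. This proves~(\ref{tw:split}), and~(\ref{tw:res}) follows by applying~(\ref{tw:split}) over $L$.

For~(\ref{tw:trace}), write $\delta(Q) = \delta_\chi(P)$, and choose geometric points $R$ and $Q'$ with $\phi R=P$ and $\ell Q'=Q$. After changing $Q'$ by an $\ell$-torsion point, the cocycles $gR-R$ and $gQ'-Q'$ are equal. Then $g(Q'-R_{j-\chi(g)}) = Q'-R_j$ for all $g$ and $j$. Hence $Q'-R_0$ lies in $E(L)$, and its trace is $\sum_j (Q'-R_j) = Q$.
\end{proof}

\subsection{Local conditions}

For the rest of this section, $E$ is an elliptic curve over a number field $B$. For each place $v$, put $W_v = \delta(E(B_v))$. This subgroup of $\H^1(B_v,E[\ell])$ is its own annihilator under the local Tate pairing $\langle\ ,\ \rangle_v$. At a finite place of good reduction not dividing $\ell$, it is the unramified subgroup.

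\begin{definition}
Let $q \nmid \ell$ be a finite place of good reduction. We call $q$ \emph{silent} for $E$ if Frobenius fixes no non-zero vector of $E[\ell]$, and \emph{unipotent} for $E$ if Frobenius acts on $E[\ell]$ as a unipotent matrix other than the identity.
\end{definition}

By local duality and the Euler characteristic formula, $\H^1(B_q,E[\ell])$ is zero at a silent place and has dimension $2$ at a unipotent place. At a unipotent place $B_q$ contains the $\ell$th roots of unity, so it has ramified characters of order $\ell$.

\begin{lemma}\label{lem:local}
Let $q \nmid \ell$ be a finite place of good reduction, and let $\chi \colon G_{B_q} \to \Z/\ell$ be a character.
\begin{enumerate}[(i)]
\item\label{loc:nr} If $\chi$ is unramified, then the image of $\delta_\chi$ is $W_q$.
\item\label{loc:ram} If $\chi$ is ramified, then $A_\chi(B_q) = E(B_q)[\ell] + \phi A_\chi(B_q)$.
\item\label{loc:tr} If $\chi$ is ramified and $q$ is unipotent, then the image of $\delta_\chi$ is a line $W_q^\tr \neq W_q$ which does not depend on $\chi$.
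\end{enumerate}
\end{lemma}

\begin{proof}
In case~(\ref{loc:nr}), $A_\chi$ has good reduction and the degree of $\phi$ is prime to the residue characteristic $p$. By Lang's theorem, the image of $\delta_\chi$ is the unramified subgroup.

If $\chi$ is ramified, then it cuts out a totally ramified extension, and a point of trace zero reduces to an $\ell$-torsion point. So $A_\chi(B_q)$ is the sum of $E(B_q)[\ell]$ and a pro-$p$ group stable under $\sigma$. On the latter $\phi$ is bijective, since $\phi^{\ell-1}$ is $\ell$ times a unit. This proves~(\ref{loc:ram}).

Suppose in addition that $q$ is unipotent, and let $t$ generate $E(B_q)[\ell]$. Applying~\eqref{eq:R} to $P=(t,\dotsc,t)$ gives
\begin{equation}\label{eq:transverse}
\delta_\chi(t) = \delta\big(\tbinom{\ell}{2}t\big) - \chi \cdot t.
\end{equation}
This class is ramified, and it spans the image of $\delta_\chi$. Any other ramified character has the form $c\chi+\psi$, with $c \neq 0$ and $\psi$ unramified. The class $\psi \cdot t$ is zero, because $t$ lies in the image of Frobenius minus the identity. For $\ell=2$ we have $c=1$, while for odd $\ell$ the first term on the right of~\eqref{eq:transverse} vanishes. In both cases the line is unchanged.
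\end{proof}

We will use quadratic forms $\theta_v$ on the groups $\H^1(B_v,E[\ell])$ with the following properties: the bilinear form of $\theta_v$ is the Tate pairing; every global class $\xi$ satisfies $\sum_v \theta_v(\xi_v)=0$; and $\theta_v$ vanishes on $W_v$ and, if $v$ is unipotent, on $W_v^\tr$.

For odd $\ell$, take $\theta_v(x) = \frac12 \langle x,x \rangle_v$. This vanishes on $\chi \cdot t$ because the Weil pairing is alternating. For $\ell=2$, take the forms defined by the theta group of $2[0]$, as in Poonen and Rains~\cite[Section~4]{PR}. They vanish on Kummer images and are unchanged by quadratic twisting~\cite[Section~5]{KMR}, so they also vanish on $W_v^\tr$.

A non-degenerate quadratic plane has at most two isotropic lines. At a unipotent place, the isotropic lines are therefore exactly $W_q$ and $W_q^\tr$.

\subsection{Changing one local condition}

For a finite set $\Lambda$ of unipotent places, define
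\[
\Sel(E,\Lambda) = \{ \xi \in \H^1(B,E[\ell]) \mid \xi_v \in W_v^\tr \text{ for } v \in \Lambda, \ \xi_v \in W_v \text{ for } v \notin \Lambda \}.
\]
Thus $\Sel(E,\emptyset)$ is the usual $\ell$-Selmer group. The following argument is familiar from~\cite{MR10,KMR}.

\begin{lemma}\label{lem:step}
Let $q \notin \Lambda$ be a unipotent place. If $\loc_q$ is non-zero on $\Sel(E,\Lambda)$, then $\Sel(E,\Lambda \cup \{q\})$ is its kernel. Otherwise, $\Sel(E,\Lambda \cup \{q\})$ contains $\Sel(E,\Lambda)$ with codimension $1$.
\end{lemma}

\begin{proof}
Let $V$ be the group of classes satisfying the conditions defining $\Sel(E,\Lambda)$ at all places other than $q$. Each of those conditions is its own annihilator. By Poitou--Tate duality, the same is true of $\loc_q V$, which is therefore a line. The reciprocity law for the $\theta_v$ shows that this line is isotropic, so it is $W_q$ or $W_q^\tr$. In the first case, $\Sel(E,\Lambda)$ is $V$, and $\Sel(E,\Lambda \cup \{q\})$ is the kernel of $\loc_q$ on $V$. In the second case the two groups exchange r\^oles.
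\end{proof}

\section{Splitting two classes at once}\label{sec:split}

\subsection{The arithmetic setting}

In this section, $E_1$ and $E_2$ are $\ell$-independent elliptic curves over a number field $F$, and their Tate--Shafarevich groups over all finite extensions of $F$ are finite.

\begin{definition}
A finite set $U$ of places of $F$ is \emph{odd} if the following holds for both $i=1$ and $i=2$. Each place in $U$ is real, or is a place of good or split multiplicative reduction for $E_i$; and the number of places in $U$ which are real or multiplicative for $E_i$ is odd.
\end{definition}

We assume given an odd set $U$. Let $S \supset U$ be a finite set of places containing the archimedean places, the places above $\ell$, and the bad places of both curves. By weak approximation, we can choose a quadratic extension $K/F$ which is non-split at $U$, split at $S \setminus U$, and ramified at some place outside $S$. The last condition makes $K$ linearly disjoint from $F(E_1[\ell],E_2[\ell])$, so the curves remain $\ell$-independent over $K$.

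We need two theorems of Dokchitser and Dokchitser: \cite[Theorem~1.2]{DD11} and~\cite[Proposition~4.17]{DD10}. The second is stated there for Selmer coranks, which equal the ranks under our hypothesis.

\begin{fact}\label{fact:DD}
Let $E$ be an elliptic curve over a number field $F$, with finite Tate--Shafarevich group over every finite extension.
\begin{enumerate}[(i)]
\item\label{DD:parity} Over every finite extension $K/F$, the global root number of $E$ is $(-1)^{\rk E(K)}$.
\item\label{DD:dihedral} Let $L/F$ be dihedral of degree $2\ell$, with $\ell$ an odd prime, and let $K$ and $L'$ be intermediate fields of degrees $2$ and $\ell$. Then
\[
\rk E(K) + \frac{2}{\ell-1}\big(\rk E(L') - \rk E(F)\big) \equiv \ord_\ell \frac{C(E/L)}{C(E/K)} \pmod 2.
\]
Here $C(E/K) = \prod_{v \nmid \infty} c_v |\omega/\omega_v|_v$, where $c_v$ is the Tamagawa number, $\omega_v$ is a N\'eron differential, and $\omega$ is a fixed invariant differential over $F$.
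\end{enumerate}
\end{fact}

\begin{lemma}\label{lem:odd}
For $i=1,2$, both the rank of $E_i(K)$ and the dimension of the $\ell$-Selmer group of $E_i$ over $K$ are odd.
\end{lemma}

\begin{proof}
Local root numbers are $+1$ at good places, and $-1$ at archimedean and split multiplicative places. The places of $K$ above $S \setminus U$ come in pairs with equal root numbers, and there is one place above each element of $U$. So the global root number is $-1$, and the rank is odd by Fact~\ref{fact:DD}(\ref{DD:parity}). The statement about the Selmer group follows, since $E_i(K)[\ell]$ is zero and the Cassels--Tate pairing shows that $\Sha(E_i/K)[\ell]$ has even dimension.
\end{proof}

For $\ell=2$ we will use arbitrary quadratic characters of $K$; for odd $\ell$ we will use characters of $K$ which are dihedral over $F$. To treat the two cases together, put
\[
B = \begin{cases} K & \text{if $\ell=2$,} \\ F & \text{if $\ell$ is odd.} \end{cases}
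\]
In both cases $[K:B]$ is prime to $\ell$. Let $\eta \colon G_B \to \{\pm 1\}$ be the character cutting out $K$, and for odd $\ell$ let $E_i^\eta$ be the corresponding quadratic twist. Let $\Sigma$ be the set of places of $B$ which lie above $S$ or ramify in $K$. From now on, the groups $\Sel(\,\cdot\,,\Lambda)$ are taken over $B$.

The group $\Gamma = G_{K(\mu_\ell)}$ is normal in $G_B$, has index prime to $\ell$, and maps onto $\SL_2(\F_\ell) \times \SL_2(\F_\ell)$. Consider a place $q \notin \Sigma$ of $B$ whose Frobenius lies in $\Gamma$. We say that $q$ is of \emph{type $0$} if it is silent for both curves. For $i=1,2$, we say that $q$ is of \emph{type $i$} if it is unipotent for $E_i$ and silent for the other curve. All these places split in $K$.

Here is the main result of this section.

\begin{theorem}\label{thm:split}
For $i=1,2$, let $\Lambda_i$ be a finite set of places of type $i$, and let $\xi_i$ be a non-zero element of $\Sel(E_i,\Lambda_i)$. Suppose that $\Lambda_1$ is non-empty. Then there is a non-zero character $\chi \colon G_K \to \Z/\ell$, locally trivial at every place above $S$, such that for both values of $i$ the restriction of $\xi_i$ to $K$ lies in the image of $\delta_\chi$.
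\end{theorem}

The proof occupies the rest of the section. We first shrink the Selmer groups, and then find a character whose twists have the chosen local conditions.

\subsection{Choosing auxiliary places}

\begin{lemma}\label{lem:cheb}
Fix $i \in \{1,2\}$. Let $V$ be a finite subgroup of $\H^1(B,E_i[\ell])$, and let $V_0 \subset V$ have codimension at most $1$. If $\ell$ is odd, let $V_0' \subset V' \subset \H^1(B,E_i^\eta[\ell])$ be a second such pair. Then there are infinitely many places $q$ of type $i$ at which all these classes are unramified, and for which the kernels of $\loc_q$ on $V$ and $V'$ are $V_0$ and $V_0'$.
\end{lemma}

\begin{proof}
Write $M = E_i[\ell]$ and $M' = E_i^\eta[\ell]$; for $\ell=2$, omit the primed objects throughout. The modules $M$ and $M'$ are absolutely irreducible, even on restriction to $\Gamma$. They are not isomorphic: an isomorphism would commute with $\Gamma$ and so be a scalar, whereas $\eta$ is non-trivial.

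Put $\Omega = K(E_1[\ell],E_2[\ell])$. The group $\Gal(\Omega/B)$ has a normal subgroup of order prime to $\ell$ with no non-zero invariants in $M$ or $M'$. For odd $\ell$, take the subgroup generated by the image of an element of $\Gamma$ acting as $(-1,-1)$; for $\ell=2$, take $A_3 \times A_3$. It follows that $\H^1(\Gal(\Omega/B),M)$ and $\H^1(\Gal(\Omega/B),M')$ vanish. Hence restriction to $G_\Omega$ is injective on $V$ and on $V'$.

Evaluating cocycles gives a $G_B$-equivariant homomorphism
\[
G_\Omega \to \Hom(V,M) \oplus \Hom(V',M'),
\]
which we claim is surjective. The target is semisimple. If the image were proper, it would be killed by a non-zero $G_B$-homomorphism to $M$ or to $M'$. By Schur's lemma, such a homomorphism is evaluation at a non-zero element of $V$ or $V'$, and that element would restrict to zero on $G_\Omega$. This proves the claim.

Choose $\gamma \in \Gamma$ acting as a non-trivial unipotent on $E_i[\ell]$, and without non-zero fixed vectors on the $\ell$-torsion of the other curve. For $h \in G_\Omega$ and any cocycle $y$ we have $y(h\gamma) = y(h)+y(\gamma)$. By the claim, we can choose $h$ so that the maps
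\[
V \to M/(\gamma-1)M \cong \F_\ell, \qquad V' \to M'/(\gamma-1)M' \cong \F_\ell
\]
given by $y \mapsto y(h\gamma)$ have kernels $V_0$ and $V'_0$. Take a finite Galois extension of $B$ containing $\Omega$ over which all the classes vanish. By Chebotarev's theorem, infinitely many places are unramified in it with Frobenius $h\gamma$. At such a place, the maps just described are the localisation maps.
\end{proof}

The next lemma will supply the classes to which we apply Theorem~\ref{thm:split}.

\begin{lemma}\label{lem:prescribe}
Fix $i \in \{1,2\}$, and let points $a_v \in E_i(B_v)$ be given for $v \in \Sigma$. Then there are a place $q$ of type $i$ and a non-zero class $\xi \in \Sel(E_i,\{q\})$ such that $\xi_v = \delta(a_v)$ for all $v \in \Sigma$.
\end{lemma}

\begin{proof}
Let $V \subset \H^1(B,E_i[\ell])$ be the finite group of classes unramified outside $\Sigma$. The linear form
\[
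\lambda(y) = \sum_{v \in \Sigma} \langle \delta(a_v), y_v \rangle_v
\]
on $V$ vanishes on $\Sel(E_i,\emptyset)$. By Lemma~\ref{lem:cheb}, there is a place $q$ of type $i$ such that $\loc_q$ and $\lambda$ have the same kernel on $V$. Lemma~\ref{lem:step} then shows that $\Sel(E_i,\{q\})$ contains $\Sel(E_i,\emptyset)$, and also contains a class $c$ with $c_q \neq 0$.

For $y \in V$, reciprocity gives
\[
\sum_{v \in \Sigma} \langle c_v, y_v \rangle_v = - \langle c_q, y_q \rangle_q.
\]
The lines $W_q^\tr$ and $W_q$ pair non-trivially, so this linear form in $y$ has the same kernel as $\lambda$. After multiplying $c$ by a non-zero scalar, we may assume that it equals $\lambda$. Then the family $(c_v - \delta(a_v))_{v \in \Sigma}$ is orthogonal to $V$. By Poitou--Tate duality, it is the localisation of some $s \in V$. Its components lie in the $W_v$, so $s$ belongs to $\Sel(E_i,\emptyset)$. We take $\xi = c-s$, which is non-zero because it is ramified at $q$.
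\end{proof}

\begin{lemma}\label{lem:shrink}
Fix $i \in \{1,2\}$. Let $\Lambda$ be a finite set of places of type $i$, and let $\xi \in \Sel(E_i,\Lambda)$ be non-zero. Then there is a finite set $\Lambda' \supset \Lambda$ of places of type $i$ such that $\Sel(E_i,\Lambda')$ is spanned by $\xi$ and, in addition:
\begin{enumerate}[(i)]
\item if $\ell=2$, then $\Lambda'$ has an even number of elements;
\item if $\ell$ is odd, then $\Sel(E_i^\eta,\Lambda')=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\ell=2$. As long as $\Sel(E_i,\Lambda)$ has dimension at least $2$, Lemmas~\ref{lem:cheb} and~\ref{lem:step} allow us to add one place to $\Lambda$ so as to replace this group by a hyperplane containing $\xi$. We thus reach a group of dimension $1$. The dimension of $\Sel(E_i,\emptyset)$ is odd by Lemma~\ref{lem:odd}, and adding any one unipotent place changes the dimension by $\pm 1$. So $\Lambda'$ has even size.

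Now suppose that $\ell$ is odd. Let $m \ge 1$ and $n \ge 0$ be the dimensions of $\Sel(E_i,\Lambda)$ and $\Sel(E_i^\eta,\Lambda)$. The $\ell$-Selmer group of $E_i$ over $K$ is $\Sel(E_i,\emptyset) \oplus \Sel(E_i^\eta,\emptyset)$, and each place of type $i$ changes both dimensions by $\pm 1$. Hence $m+n$ is odd. By Lemmas~\ref{lem:cheb} and~\ref{lem:step}, we can add one place so as to make any of the following moves, keeping $\xi$ in the first group:
\begin{align*}
(m,n) &\mapsto (m-1,n-1) && \text{if $m \ge 2$ and $n \ge 1$;} \\
(m,0) &\mapsto (m-1,1) && \text{if $m \ge 3$;} \\
(1,n) &\mapsto (2,n-1) && \text{if $n \ge 2$.}
\end{align*}
Some move is available unless $(m,n)=(1,0)$, and each of the last two moves can be followed by the first. So we can decrease $m+n$ until we reach $(1,0)$.
\end{proof}

\subsection{Constructing the character}

Let $\F_\ell(\eta)$ denote $\Z/\ell$ with $G_B$ acting through $\eta$. At places which split in $K$, its local cohomology classes are simply characters.

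\begin{lemma}\label{lem:character}
For $i=1,2$, let $\Lambda_i$ be a finite set of places of type $i$, of even size if $\ell=2$. Then there is a class in $\H^1(B,\F_\ell(\eta))$ which is locally trivial at every place of $\Sigma$, ramified at every place of $\Lambda = \Lambda_1 \cup \Lambda_2$, and otherwise ramified only at places of type $0$.
\end{lemma}

\begin{proof}
Put $\chi_v=0$ for $v \in \Sigma$, and choose a ramified character $\chi_v$ for each $v \in \Lambda$. The Cartier dual of $\F_\ell(\eta)$ is $\mu_\ell(\eta)$. Let $D \subset \H^1(B,\mu_\ell(\eta))$ be the finite group of classes unramified outside $\Sigma \cup \Lambda$. Let $D_0 \subset D$ consist of those classes which vanish at all places of type $0$. As $D$ is finite, $D_0$ is already cut out by a finite set $\Lambda_0$ of such places. By Poitou--Tate duality, there is a global class with the local components $\chi_v$ on $\Sigma \cup \Lambda$, unramified outside $\Sigma \cup \Lambda \cup \Lambda_0$, provided that
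\begin{equation}\label{eq:obstruction}
\sum_{v \in \Lambda} \langle \chi_v, y_v \rangle_v = 0 \qquad \text{for all } y \in D_0.
\end{equation}

Take $y \in D_0$. Since $\Gamma$ acts trivially on $\mu_\ell(\eta)$, the restriction of $y$ to $\Gamma$ is a homomorphism. By Chebotarev's theorem, it vanishes on every element of $\Gamma$ having no non-zero fixed vector in $E_1[\ell] \oplus E_2[\ell]$. These elements generate the inverse image of some subgroup $\Gamma_0$ of $\SL_2(\F_\ell) \times \SL_2(\F_\ell)$.

If $\ell$ is odd, then $\Gamma_0$ contains $(-1,-1)$, $(-\tau,-1)$ and $(-1,-\tau)$ for every unipotent $\tau$, and so is the whole group. Thus $y$ vanishes on $\Gamma$, whose index is prime to $\ell$. We conclude that $D_0=0$.

If $\ell=2$, then $\Gamma_0 = A_3 \times A_3$. So $D_0$ lies in the subgroup of $B^\times/B^{\times 2}$ generated by the discriminants $\Delta_1, \Delta_2$ of the two curves. The class of $\Delta_i$ is unramified and non-trivial at places of type $i$, and trivial at places of type $3-i$. For $y=\Delta_i$, the sum in~\eqref{eq:obstruction} is therefore the size of $\Lambda_i$ modulo $2$, which is zero.
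\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Enlarge each $\Lambda_i$ as in Lemma~\ref{lem:shrink}, and let $\chi$ be the restriction to $G_K$ of the class given by Lemma~\ref{lem:character}. It is non-zero, being ramified above $\Lambda_1$; let $L/K$ be the extension it cuts out. Fix $i$, and let $A$ be the twist of $E_i$ by $\chi$. Let $\Sel_\phi \subset \H^1(K,E_i[\ell])$ be the group of classes which lie in the image of the local map $\delta_\chi$ at every place.

Lemmas~\ref{lem:twist}(\ref{tw:split}) and~\ref{lem:local} determine these local images. Above $\Lambda_i$ they are the lines $W^\tr$. The other places at which $\chi$ ramifies are silent for $E_i$, and so impose no condition. At all remaining places we obtain the Kummer image of $E_i$. Consequently
\[
\Sel_\phi = \begin{cases} \Sel(E_i,\Lambda_i) & \text{if $\ell=2$,} \\ \Sel(E_i,\Lambda_i) \oplus \Sel(E_i^\eta,\Lambda_i) & \text{if $\ell$ is odd,} \end{cases}
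\]
where in the second case we have decomposed into eigenspaces for $\Gal(K/B)$. In both cases $\Sel_\phi$ is the line spanned by the restriction of $\xi_i$. It remains only to show that $A(K)/\phi A(K)$ is non-zero.

Suppose that $\ell=2$. Then $A$ is an elliptic curve which becomes isomorphic to $E_i$ over $L$. So $\Sha(A/K)$ is finite, and its $2$-torsion has even dimension. That $2$-torsion is the quotient of the line $\Sel_\phi$ by $A(K)/2$, and hence $A(K)/2 \neq 0$.

Suppose that $\ell$ is odd. The non-trivial element of $\Gal(K/F)$ sends $\chi$ to $-\chi$, so $L/F$ is dihedral of degree $2\ell$. Every bad place of $E_i$ over $K$ splits completely in $L$, which gives $C(E_i/L) = C(E_i/K)^\ell$. The right-hand side of the congruence in Fact~\ref{fact:DD}(\ref{DD:dihedral}) is therefore even. Since $\rk E_i(K)$ is odd, we obtain $\rk E_i(L') > \rk E_i(F)$. As $L' \cap K=F$, it follows that $\Gal(L/K)$ acts non-trivially on $E_i(L) \otimes \Q$. Thus $A(K)$ is a finitely generated $\Z[\zeta_\ell]$-module of positive rank, and its quotient by $\phi = \zeta_\ell-1$ is non-zero.
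\end{proof}

\section{Application: products of elliptic curves}\label{sec:products}

We can now show that there is no constraint at all on the local components of a class in the Albanese kernel. By Lemma~\ref{lem:good}, the product in the following statement has only finitely many non-zero factors.

\begin{theorem}\label{thm:main}
Let $E_1, \dotsc, E_d$ be elliptic curves over a number field $k$ satisfying conditions~(\ref{hyp:ind}), (\ref{hyp:sign}) and~(\ref{hyp:sha}), and let $X$ be their product. Then the map
\[
T(X) \to \prod_v T(X_v)/\ell
\]
is surjective.
\end{theorem}

We draw the consequences first, and give the proof afterwards.

\begin{corollary}\label{cor:E}
Under the hypotheses of Theorem~\ref{thm:main}, the complex~\eqref{eq:E} is exact for $X$.
\end{corollary}

\begin{proof}
Let $z$ be an element of the middle group which is orthogonal to $\Br X(\ell)$. Its push-forward to $E_i$ is orthogonal to $\Br E_i(\ell)$. Since $\Sha(E_i/k)$ is finite, the case of curves shows that this push-forward comes from the completion of $\CH_0(E_i)$. Pushing back to $X$ along the $i$th coordinate axis shows that $\pi_\emptyset z$ and $\pi_{\{i\}} z$ come from global classes.

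The sum of the remaining $\pi_I z$ lies in the image of the completion of $\prod_v T(X_v)$. A homomorphism of Abelian groups which is surjective modulo $\ell$ induces a surjection on $\ell$-adic completions, by successive approximation. So Theorem~\ref{thm:main} shows that this sum also comes from a global class.
\end{proof}

\begin{corollary}
Let $E_1, \dotsc, E_d$ be elliptic curves over $k$ which, over $\bar{k}$, have no complex multiplication and are pairwise non-isogenous. Suppose that~(\ref{hyp:sign}) and~(\ref{hyp:sha}) hold. Then~\eqref{eq:E} is exact for their product at all but finitely many primes~$\ell$.
\end{corollary}

\begin{proof}
Serre's open image theorem for pairs of curves~\cite[Section~6]{Serre}, together with Faltings's isogeny theorem~\cite{Faltings}, gives~(\ref{hyp:ind}) for all large $\ell$.
\end{proof}

\begin{corollary}\label{cor:almostall}
Suppose that elliptic curves over number fields have finite Tate--Shafarevich groups. Then Conjecture~(E) holds for $E_1 \times E_2$ for a set of pairs of elliptic curves over $\Q$ of density one, the pairs being ordered by height.
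\end{corollary}

\begin{proof}
Jones~\cite{Jones} proved that, for almost all pairs, the adelic Galois image has index $4$ in the group of pairs of invertible matrices over $\widehat{\Z}$ with equal determinants. For $\ell \ge 5$, the group $\SL_2(\F_\ell) \times \SL_2(\F_\ell)$ is perfect, and so has no proper subgroup of index at most $4$. These pairs are therefore $\ell$-independent for all $\ell \ge 5$. For $\ell=2$ and $\ell=3$, almost all pairs are $\ell$-independent by Hilbert's irreducibility theorem.
\end{proof}

\begin{example}\label{ex}
Consider the curves
\[
E_1 \colon y^2+y = x^3-x, \qquad E_2 \colon y^2+y = x^3+x^2
\]
over $\Q$, of discriminants $37$ and $-43$. Both have surjective mod $\ell$ representation for every $\ell$: see~\cite[Section~5.5]{Serre}. Given $\ell$, choose $p \in \{37,43\}$ different from $\ell$. Some element of the inertia group at $p$ acts as a non-trivial unipotent on the $\ell$-torsion of one curve, and trivially on that of the other. Its conjugates generate one factor of $\SL_2(\F_\ell) \times \SL_2(\F_\ell)$. Since the two representations have the same determinant, surjectivity then gives the other factor. So the curves are $\ell$-independent for every $\ell$, and condition~(\ref{hyp:sha}) implies Conjecture~(E) for $E_1 \times E_2$.
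\end{example}

To prove Theorem~\ref{thm:main}, we first globalise all but one of the entries of a local symbol. This is easy, because we ask for nothing at the other places.

\begin{lemma}\label{lem:globalise}
Suppose that $E_1, \dotsc, E_d$, with $d \ge 2$, satisfy~(\ref{hyp:ind}) and~(\ref{hyp:sign}). Let $F_0$ be a finite extension of a completion $k_{v_0}$, and let $b_i \in E_i(F_0)$ be given for $2 \le i \le d$. Then there is a finite extension $F/k$ with the following properties:
\begin{enumerate}[(i)]
\item\label{gl:ind} $E_1$ and $E_2$ are $\ell$-independent over $F$;
\item\label{gl:places} $F$ has a place $w_0$ above $v_0$ with completion $F_0$, and an odd set $U$ which does not contain $w_0$ and lies above real places and bad places of $E_1 \times E_2$;
\item\label{gl:points} there are points $Q_i \in E_i(F)$ with $Q_i - b_i \in \ell E_i(F_0)$ for $2 \le i \le d$.
\end{enumerate}
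\end{lemma}

\begin{proof}
We make a finite list of local fields, each finite over a completion of $k$, beginning with $F_0$. If $k$ has a real place, add that completion to the list. Otherwise, for $i=1,2$, choose a place at which $j(E_i)$ is not integral, and add a finite extension of that completion over which each of $E_1$ and $E_2$ has good or split multiplicative reduction. Finally, add completions $k_v$ whose Frobenius elements represent all conjugacy classes of $\Gal(k(E_1[\ell],E_2[\ell])/k)$.

By Krasner's lemma and weak approximation, some finite extension $F/k$ has pairwise distinct places with the listed completions. For any such $F$, the image of $G_F$ meets every conjugacy class of the Galois group just mentioned, and so is the whole group. This gives~(\ref{gl:ind}). For $U$ we take the listed real place, if there is one. Otherwise we have two listed places, the $i$th of which is multiplicative for $E_i$. If one of them is multiplicative for both curves, we take that place alone; if not, we take both. This gives~(\ref{gl:places}).

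Properties~(\ref{gl:ind}) and~(\ref{gl:places}) persist in any quadratic extension of $F$ split at the listed places, so we may treat the $b_i$ one at a time. The subgroup $\ell E_i(F_0)$ is open, and so we may assume that $2b_i \neq 0$. Write $E_i$ as $y^2=f(x)$. Choose $x \in F$ close to $x(b_i)$ at $w_0$, and such that $f(x)$ is a non-zero square at every listed place. Require also that $x$ have a simple pole at some further place at which $f$ is monic and integral, so that $f(x)$ is not a square in $F$. Then $F(\sqrt{f(x)})$ has two places above $w_0$, and at one of them the point $(x,\sqrt{f(x)})$ is close to $b_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $S_k$ consist of the archimedean places of $k$, the places above $\ell$, and the bad places of all the $E_i$. By Lemma~\ref{lem:good}, only places in $S_k$ matter. By Lemma~\ref{lem:symbols}, after renumbering the curves, it is enough to treat a class
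\[
t = N_{F_0/k_{v_0}} \{a, b_2, \dotsc, b_r\} \in T(X_{v_0})/\ell, \qquad v_0 \in S_k, \quad r \ge 2.
\]
We must find an element of $T(X)$ which maps to $t$ at $v_0$, and to zero at the other places of $S_k$. We may assume that $b_2 \notin \ell E_2(F_0)$, since otherwise $t=0$.

Apply Lemma~\ref{lem:globalise}, with $b_i=0$ for $i>r$, to obtain $F$, $w_0$, $U$ and the points $Q_i$. Let $S$ be the set of places of $F$ above $S_k$, and choose $K$ and $B$ as in Section~\ref{sec:split}. The place $w_0$ splits in $K$, so $B$ has a place above it with completion $F_0$; we again call this place $w_0$. For $w \in \Sigma$, put $a_w=a$ if $w=w_0$, and $a_w=0$ otherwise.

Lemma~\ref{lem:prescribe} gives a place $q$ of type $1$ and a non-zero class $\xi_1 \in \Sel(E_1,\{q\})$ with localisations $\delta(a_w)$ on $\Sigma$. Put $\xi_2 = \delta(Q_2) \in \Sel(E_2,\emptyset)$; this class is non-zero, as we see by localising at $w_0$. Let $L/K$ be the cyclic extension given by Theorem~\ref{thm:split}. By parts~(\ref{tw:res}) and~(\ref{tw:trace}) of Lemma~\ref{lem:twist}, there are points $P \in E_1(L)$ and $Q \in E_2(L)$ such that
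\[
\delta(P) = \xi_1|_L \qquad \text{and} \qquad \Tr_{L/K} Q = Q_2.
\]
Define
\[
z = N_{L/K} \{P, Q, Q_3, \dotsc, Q_r\} \in T(X_K).
\]

Let $u$ be a place of $K$ above $S_k$, and let $w$ be the place of $B$ below it. Since $u$ splits completely in $L$, there are $\ell$ embeddings of $L$ into $K_u$ over $K$. Write $P^{(j)}$ and $Q^{(j)}$ for the images of $P$ and $Q$ under these embeddings. Each $P^{(j)}$ has Kummer class $\delta(a_w)$, and so is congruent to $a_w$ modulo $\ell E_1(K_u)$. The sum of the $Q^{(j)}$ is $Q_2$. In $T(X_{K_u})/\ell$, we therefore have
\[
z = \sum_j \{P^{(j)}, Q^{(j)}, Q_3, \dotsc, Q_r\} = \{a_w, Q_2, Q_3, \dotsc, Q_r\}.
\]
This is zero unless $w=w_0$, and in that case it is $\{a, b_2, \dotsc, b_r\}$.

The localisation of $N_{K/k} z$ at a place $v$ is the sum of the push-forwards of the localisations of $z$ at the places above $v$. It is thus $[K:B]\,t$ at $v_0$, and zero at the other places of $S_k$. Since $[K:B]$ is prime to $\ell$, a suitable multiple of $N_{K/k}z$ is the required class.
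\end{proof}

\section{Application: Kummer surfaces}\label{sec:kummer}

Let $Y$ be the minimal resolution of $(E_1 \times E_2)/\{\pm 1\}$. This is a K3 surface. Write $A_0(Y)$ for the group of classes of zero-cycles of degree zero.

\begin{theorem}\label{thm:kummer}
Let $E_1, E_2$ be elliptic curves over a number field $k$ satisfying conditions~(\ref{hyp:ind}), (\ref{hyp:sign}) and~(\ref{hyp:sha}). Then the map
\[
A_0(Y) \to \prod_v A_0(Y_v)/\ell
\]
is surjective, and the complex~\eqref{eq:E} is exact for $Y$.
\end{theorem}

In particular, finiteness of Tate--Shafarevich groups implies Conjecture~(E) for the Kummer surfaces of the pairs in Corollary~\ref{cor:almostall} and Example~\ref{ex}.

For the proof, we need generators for $A_0(Y)$. Write $E_i$ as $y^2=f_i(x)$, so that $Y$ is birational to the surface $z^2=f_1(x_1)f_2(x_2)$. Let $F$ be an extension of $k$. For $c \in F^\times$, let $E_i^c$ be the twist $cy^2=f_i(x)$. The formula $z=cy_1y_2$ defines a rational map
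\[
\rho_c \colon E_1^c \times E_2^c \dashrightarrow Y_F,
\]
which becomes a morphism after blowing up the $2$-torsion points. Blowing up does not change $\CH_0$, so we may define
\[
(a,b)_c = \rho_{c*} \{a,b\} \in A_0(Y_F) \qquad \text{for } a \in E_1^c(F), \ b \in E_2^c(F).
\]
This class is additive in $a$ and in $b$. The exceptional curve of $Y$ over the origin is isomorphic to $\P^1_k$; fix a rational point $o$ on it.

\begin{lemma}\label{lem:kummer}
The group $A_0(Y_F)$ is generated by the classes $N_{F'/F} (a,b)_c$, where $F'/F$ is finite and $a,b,c$ are defined over $F'$. If $2b=0$, then $(a,b)_c=0$.
\end{lemma}

\begin{proof}
If $2b=0$, then the restriction of $\rho_c$ to $E_1^c \times \{b\}$ factors through $x_1 \colon E_1^c \to \P^1$. Hence $\rho_{c*}[a,b] = \rho_{c*}[0,b]$. Applying this to both $b$ and $0$ proves the second statement. The same argument, applied to both factors, gives
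\[
\rho_{c*}[a,0] = \rho_{c*}[0,b] = \rho_{c*}[0,0] = [o]
\]
for all $a$ and $b$. Therefore $(a,b)_c = \rho_{c*}[a,b] - [o]$.

By the moving lemma, $A_0(Y_F)$ is generated by the classes $N_{F'/F}([y]-[o])$, where $y = (x_1,x_2,z)$ is an $F'$-point with $z \neq 0$. Taking $c=f_1(x_1)$, such a point is the image under $\rho_c$ of the pair $a=(x_1,1)$, $b=(x_2,z/c)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kummer}]
Exactness follows from surjectivity. Indeed, class field theory shows that the local degrees of a family orthogonal to $\Br k(\ell)$ come from a single element of $\Z_\ell$. Subtracting that multiple of $[o]$, we are left with a family of degree zero, and we conclude as in Corollary~\ref{cor:E}.

Suppose first that $\ell$ is odd, and put $X = E_1 \times E_2$. For any extension $F/k$, twice a generator from Lemma~\ref{lem:kummer} is a push-forward from a field in which $c$ is a square. So the cokernel of $\rho_{1*} \colon T(X_F) \to A_0(Y_F)$ is killed by $2$. Applying this to each $k_v$, we deduce the result from Theorem~\ref{thm:main}.

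Now let $\ell=2$, and let $S_k$ be as in the proof of Theorem~\ref{thm:main}. We claim that $A_0(Y_v)/2=0$ for $v \notin S_k$. Consider a class $(a,b)_c$ over a finite extension of $k_v$. If $c$ has even valuation, then the twists have good reduction, and the class is divisible by $2$ by Lemma~\ref{lem:good}. If $c$ has odd valuation, then Lemma~\ref{lem:local}(\ref{loc:ram}) shows that $b$ differs from a $2$-torsion point by a multiple of $2$, and we apply Lemma~\ref{lem:kummer}. This proves the claim.

It remains to realise a class $N_{F_0/k_{v_0}} (a,b)_{c_0}$ at a place $v_0 \in S_k$, together with zero at the other places of $S_k$. Choose $F$, $w_0$ and $U$ as in parts~(\ref{gl:ind}) and~(\ref{gl:places}) of Lemma~\ref{lem:globalise}. Choose $c \in F^\times$ which lies in the square class of $c_0$ at $w_0$ and is a square at each place of $U$. The curves $E_1^c$ and $E_2^c$ are $2$-independent over $F$, the set $U$ is odd for them, and their Tate--Shafarevich groups over all finite extensions are finite. We may therefore apply Section~\ref{sec:split} to these curves, taking $S$ to contain all places above $S_k$. Here $B=K$; fix a place $u_0$ of $K$ above $w_0$.

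Apply Lemma~\ref{lem:prescribe} to both curves, prescribing the points $a$ and $b$ at $u_0$, and zero at the other places above $S$. Theorem~\ref{thm:split} then gives an element $e \in K^\times$, which is a square at all places above $S$, and points $P_i \in E_i^{ce}(K)$ with the following properties. At $u_0$, the points $P_1$ and $P_2$ are congruent to $a$ and $b$ modulo $2$. At every other place above $S$, both points are divisible by $2$. The class $N_{K/k} (P_1,P_2)_{ce}$ has the required localisations.
\end{proof}

\end{document}
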